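\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\G{\mathbb G}\def\PP{\mathbb P}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cT{\mathcal T}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\red{\operatorname{red}}\def\ord{\operatorname{ord}}\def\sym{\operatorname{sym}}
\def\cyc{\chi_{\mathrm{cyc}}}\def\eps{\varepsilon}\def\bs{\backslash}

\begin{document}

\title[Galois representations of large dimension in the two towers]{Galois representations of large dimension in the mod $p$ cohomology of the Lubin--Tate and Drinfeld towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

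\begin{abstract}
Let $F\neq\Q_p$ be a $p$-adic field and let $n\geq2$. We prove that Scholze's functor, applied to irreducible admissible mod $p$ representations of $\GL_n(F)$, produces irreducible Galois representations of arbitrarily large dimension. If the ramification index of $F$ exceeds $p/2$, it produces all irreducible mod $p$ Galois representations. For $n=2$ and $p$ odd this threshold is sharp. We also show that the bound on the dimension proved by Colmez, Dospinescu and Nizio\l{} for the Drinfeld tower of $\Q_p$ fails for every other $p$-adic field.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a finite extension of $\Q_p$, with ramification index $e$ and absolute Galois group $G_F$. For an admissible mod $p$ representation $\pi$ of $\GL_n(F)$, Scholze (\cite{Sc1}) uses the Lubin--Tate tower to define representations of $G_F$,
$$J^i(\pi)=H^i_{\text{\'et}}(\PP^{n-1}_{\mathbb C_p},\mathcal F_\pi).$$
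This article is about which irreducible Galois representations appear in them. We prove the following.
\begin{itemize}
\item Let $F\neq\Q_p$ and $n\geq2$. As $\pi$ runs through the \emph{irreducible} admissible representations of $\GL_n(F)$, the irreducible Galois subquotients of $J^{n-1}(\pi)$ have unbounded dimension. See Theorem \ref{mainLT}.
\item If $e>p/2$, \emph{every} irreducible mod $p$ representation of $G_F$ is such a subquotient. For $n=2$ and $p$ odd, the condition $e>p/2$ is also necessary. See Theorems \ref{mainLT} and \ref{mainsharp}.
\item If $F\neq\Q_p$, the mod $p$ cohomology of the first Drinfeld covering of the half-plane contains irreducible Galois representations of unbounded dimension. See Theorem \ref{mainDr}.
\end{itemize}
The proofs are local. The last result is proved first. It is then carried to the Lubin--Tate side by means of Schottky groups and of the isomorphism between the two towers (\cite{Fal}, \cite{Far}, \cite{SW}).

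\subsection*{The Galois action on Scholze's functor}

For $\ell\neq p$, Fargues and Scholze (\cite{FS}) attach a semisimple $n$-dimensional parameter to each irreducible mod $\ell$ representation of $\GL_n(F)$. This parameter controls the Galois action on the corresponding part of the cohomology of the tower. For $\ell=p$, Scholze's functor was introduced as evidence for a local Langlands correspondence. He shows that it recovers the expected two-dimensional Galois representation from the representations of $\GL_2(F)$ that come from automorphic forms.

For $F=\Q_p$, Colmez, Dospinescu and Nizio\l{} prove that the cohomology of the Drinfeld tower of $\GL_2$ contains no absolutely irreducible Galois representation of dimension greater than $2$. This is done in \cite{CDN1} for $p$-adic coefficients and in \cite[Theorem 0.3]{CDN2} modulo $p$. They ask what remains of their results when $F\neq\Q_p$, and they show that admissibility of the multiplicity spaces fails (\cite[Theorem 0.4]{CDN2}). That theorem concerns two-dimensional Galois representations and leaves the bound on the dimension open.

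One might therefore hope that, for $\pi$ irreducible, the constituents of $J^i(\pi)$ always belong to an $n$-dimensional parameter. Our first result rules this out for all $n\geq2$ and all $F\neq\Q_p$.

\subsection*{Where the large dimensions come from}

An irreducible mod $p$ representation of $G_F$ is determined, up to an unramified twist, by a character of tame inertia, that is, by a periodic expansion in base $p$. Its dimension grows with the period. We construct eigenvectors for inertia in the cohomology of the first Drinfeld covering, one for each periodic sequence of digits obeying a simple local rule (Definition \ref{cycle}).

The digits lie in $(0,e]$. Each of them is either an integer or belongs to one prescribed nonzero class modulo $\Z$. If $f$ is the residue degree, the digit $e$ may not be repeated $f$ times in a row. For $F=\Q_p$ the rule leaves no choice. For every other field it allows infinitely many sequences.

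\subsection*{Contents of the sections}

\subsubsection*{Construction of eigenvectors}

Sections 1 to 3 build a torsor on the half-plane by gluing Kummer torsors along the tree. There are two difficulties.
\begin{itemize}
\item Multiplication of units mixes the different characters of inertia. In Section 1 we use Witt covectors as coordinates. In these coordinates the mixing terms are negligible.
\item Correcting the gluing at one vertex creates larger errors at the next. These errors have to be removed, when they reach a fixed size, by extracting $p$-th roots. Section 2 contains the two lemmas on the Hermitian curve that make this possible, and Section 3 carries out the induction.
\end{itemize}
Filtering by valuations to reduce to coherent cohomology is the method of Bloch and Kato, applied to the Drinfeld tower in \cite{CDN2}. The $p$-adic and $p$-torsion geometry of the first covering is also studied by Pan (\cite{Pan}) and Taylor (\cite{Tay}).

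\subsubsection*{Compact quotients}

In Section 4 we show that a cohomology class fixed by an open subgroup of $G_F$ comes, near any vertex, from a quotient by a Schottky group. The combinatorial step is a version of Bowen's construction of periodic points for subshifts on free groups (\cite[\S2]{Bow}). In Section 5 we use Raynaud's classification to bound the set of characters that appear.

\subsubsection*{Passage to the Lubin--Tate tower}

Section 6 compares the two towers in height $2$. It then raises the height by parabolic induction, using a formula of Hansen and Mann (\cite{HM}). The main theorems are deduced in Section 7.

\subsection*{Conventions}

We fix a uniformizer $\varpi$ of $F$ and write $q=p^f$ for the cardinality of its residue field. We put $C=\mathbb C_p$, with residue field $k$ and valuation $v$ such that $v(\varpi)=1$ and $v(p)=e$. The completed maximal unramified extension of $F$ is $\breve F$, and $I_F$ is the inertia group.

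Representations have coefficients in a finite subfield of $k$, which we enlarge when needed. Irreducible means absolutely irreducible. A representation \emph{occurs} in $V$ if it is a subquotient of $V$ after extension of scalars.

Fix compatible roots of $\varpi$ of all orders prime to $p$. For $c\in\Z_{(p)}$, let $\omega^c(\sigma)\in k^\times$ be the reduction of $\sigma(\varpi^c)/\varpi^c$. This identifies $\Z_{(p)}/\Z$ with the group of smooth characters $I_F\to k^\times$. The restriction to $I_F$ of an irreducible smooth representation $\rho$ of $G_F$ is the sum of the elements of one orbit $\{\theta,\theta^q,\theta^{q^2},\dots\}$. The orbit determines $\rho$ up to an unramified twist. In particular, only finitely many characters $\theta$ belong to irreducible representations of a given dimension.

\section{Periodic Witt covectors}

\subsection{The formal group}

Let $d\geq1$, $\F=\F_{p^d}$ and $N=p^d-1$. Addition of Witt covectors (\cite[II.1]{Fon}), restricted to covectors of period $d$, is a commutative formal group law $\oplus$ over $\Z_p$ in variables $X=(X_i)_{i\in\Z/d}$. Its logarithm is
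$$\log(X)_i=\sum_{l\geq0}p^{-l}X_{i-l}^{p^l}.$$
Say that a series in $\Z_p[[X,Y]]$ is \emph{of type $i$} if each of its monomials can be written as a product of variables of indices $i-l_1,\dots,i-l_t$, with all $l_a\geq1$ and $\sum_a p^{-l_a}=1$. The Witt polynomials are isobaric, and $p=VF$ in characteristic $p$. Hence
\begin{equation}\label{law}
(X\oplus Y)_i=X_i+Y_i+R_i,\qquad(\ominus X)_i=-X_i+R'_i,\qquad([p]X)_i=X_{i-1}^p+pX_i+pR''_i,
\end{equation}
where $R_i$, $R_i'$ and $R_i''$ are of type $i$.

Let $\G$ be the generic fibre of this formal group over $W(\F)$. It is an open polydisc, and $[p]:\G\to\G$ is finite \'etale of degree $p^d$. The group $\mu_N$ acts on $\G$ by the automorphisms $X_i\mapsto\zeta^{p^i}X_i$. On the Lie algebra one sees that these generate an action of $W(\F)$. Thus $\G[p]$ is a one-dimensional $\F$-vector space. The height of the formal group equals its dimension, so it is of multiplicative type, and inertia acts on $\G[p]$ by the cyclotomic character $\cyc$.

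\subsection{A filtration}\label{filt}

Let $(r_i)_{i\in\Z/d}$ be positive real numbers. Put
$$m_i=pr_{i-1},\qquad\lambda_i=m_i-r_i,$$
and assume that $0<\lambda_i\leq e$ for all $i$. We consider points of $\G$ in a complete valued field in which $v(p)=e$. For $\nu\geq0$, let $B^\nu$ be the set of points such that $v(X_i)\geq m_i+\nu$ for all $i$.

\begin{lemm}\label{box}
\begin{enumerate}
\item The set $B^\nu$ is a subgroup. For $X,Y\in B^\nu$ we have
$$v((X\oplus Y)_i-X_i-Y_i)>m_i+\nu.$$
\item We have $[p]h\in B^0$ if and only if $v(h_i)\geq r_i$ for all $i$. In this case
$$v(([p]h)_i-h_{i-1}^p-ph_i)\geq m_i+e.$$
\item On the polydisc $\{v(X_i)>2e\}$, the map $[p]$ has a $\mu_N$-equivariant analytic section.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $r_i<m_i=pr_{i-1}$, we have $p^lr_{i-l}\geq m_i$ and $p^lm_{i-l}>m_i$ for $l\geq1$. The second inequality shows that a series of type $i$ has valuation $>m_i+\nu$ on $B^\nu$. This gives (1).

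Let $\tau$ be the minimum of $1$ and the numbers $v(h_i)/r_i$. The first inequality gives $v(R''_i(h))\geq\tau m_i$. If $\tau=1$, formula \eqref{law} gives the estimate in (2). It also gives $[p]h\in B^0$, because $e+r_i\geq m_i$. If $\tau<1$, choose $i$ with $v(h_{i-1})=\tau r_{i-1}$. Then $v(h_{i-1}^p)=\tau m_i$, whereas $v(ph_i)\geq e+\tau r_i>\tau m_i$. So $v(([p]h)_i)=\tau m_i<m_i$. This proves (2).

The logarithm is an isometric automorphism of the polydisc $\{v(X_i)>e/(p-1)\}$. For (3), take $X\mapsto\log^{-1}(\log(X)/p)$.
\end{proof}

\section{Two approximation lemmas on the Hermitian curve}

\subsection{Notation}

Assume that $\F$ contains $\F_{q^2}$. Let $H$ be the smooth projective curve over $\F$ with affine equation
$$xy^q-x^qy=1.$$
If $z=y/x$, this reads $x^{q+1}(z^q-z)=1$. The curve has $q+1$ points at infinity, one above each $z\in\PP^1(\F_q)$. We call them its \emph{ends}. The group $\SL_2(\F_q)$ permutes them transitively. The function $x$ has a zero of order $q$ at the end $z=\infty$, a simple pole at each other end, and no other zero or pole.

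For $1\leq j\leq q$, let $V(j)$ be the space of regular functions on the affine curve such that $\varphi(\zeta x,\zeta y)=\zeta^{-j}\varphi(x,y)$ for $\zeta\in\mu_{q+1}$. For an end $P$, let $V_P(j)$ be the corresponding eigenspace in the completion of $\F(H)$ at $P$. The order of a nonzero element of $V_P(j)$ is congruent to $j$ modulo $q+1$. We fix an end $P_0$.

\subsection{Approximation with small poles}

\begin{lemm}\label{app1}
Let $\psi_P\in V_P(j)$ be given at each end. There is $\varphi\in V(j)$ such that
$$\ord_P(\psi_P-\varphi)\geq j-(q+1)\ \text{ for all }P,\qquad\ord_{P_0}(\psi_{P_0}-\varphi)\geq j+q+1.$$
\end{lemm}

\begin{proof}
We have $V(j)=x^{q+1-j}\,\F[z,1/(z^q-z)]$. The functions $x^{q+1-j}g(z)$ of order at least $j-(q+1)$ at the ends form the sheaf $\cO(q+1-j)$ on the $z$-line. The condition at $P_0$ lowers its degree by $2$. The resulting degree is $q-1-j\geq-1$, so its $H^1$ vanishes. This is the assertion.
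\end{proof}

\subsection{Approximation modulo $p$-th powers}

\begin{lemm}\label{app2}
Let $Q$ be a power of $p$ dividing $q$. There are $\varphi\in V(j)$ and Laurent series $g_P$ at the ends such that $g_P^Q\in V_P(j)$ and $\ord_P(\varphi-g_P^Q)\geq j$ for all $P$, with equality at $P_0$.
\end{lemm}

\begin{proof}
By symmetry we may assume that $P_0$ is the end $z=0$. If $j=q$, take $\varphi=0$, $g_{P_0}=x^{-q/Q}$, and $g_P=0$ elsewhere.

If $j\leq q-1$, take $\varphi=x^{-j}$. It has order exactly $j$ at each end other than $z=\infty$, and at these ends we take $g_P=0$. The equation of the curve gives
$$x^{-j}=y^{qj}\,(1-z^{1-q})^j.$$
So $x^{-j}-y^{qj}$ has order at least $q^2-1-qj\geq j$ at $z=\infty$. There we take $g_P=y^{qj/Q}$.
\end{proof}

\section{Eigenvectors for inertia in the cohomology of the half-plane}

\subsection{Reminders on tame coverings}\label{tame}

Let $\Omega=\PP^1_F\setminus\PP^1(F)$ and let $\cT$ be the Bruhat--Tits tree. We call its vertices even or odd, so that neighbours have opposite parity. Each vertex $s$ defines an affinoid of $\Omega$ with a Gauss valuation $v_s$, and each edge defines an open annulus. Let $U_s$ be the affinoid lying above the closed ball of radius $1/2$ around $s$.

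By van der Put's theorem (\cite{FvdP}), the differences $v_{s'}(u)-v_s(u)$ identify $\cO(\Omega)^\times/F^\times$ with the group of harmonic $\Z$-valued cochains on $\cT$. Each vertex has $q+1$ edges, so we can build, vertex by vertex, a harmonic cochain congruent to $1$ modulo $q+1$ on each edge directed from even to odd. We obtain a unit $u$ such that
$$v_s(u)\equiv0\ \text{ for $s$ even},\qquad v_s(u)\equiv1\ \text{ for $s$ odd}\pmod{q+1}.$$
Let $S\to\Omega$ be the covering $w^{q+1}=u$. Over $C$ it does not depend on the choice of $u$.

The reduction of $\varpi^{-v_s(u)}u$ at $s$ has the same order $\pm1$ modulo $q+1$ at all points of $\PP^1(\F_q)$. Moreover, every element of $\F_q$ is a $(q+1)$-th power in $\F_{q^2}$. So, after adjoining $\mu_{q^2-1}$ and $\varpi^{1/(q+1)}$, the reduction of $S$ above each vertex is the curve $H$, and $S$ is an annulus above each edge. The edges at $s$ correspond to the ends of $H$.

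For $\alpha\in\frac1{q+1}\Z\setminus\Z$, let $\cL_\alpha$ be the rank one $\F_{q^2}$-local system whose monodromy is the inverse of the Kummer character of $w^{(q+1)\alpha}$. It is defined over $F(\mu_{q+1})$, and it has no nonzero section on $U_{s,C}$.

\subsection{Levels and cycles}

Fix such an $\alpha$ and an element $c\in\Z_{(p)}$. Multiplication by $p$ is bijective on $\Z_{(p)}/\Z$. So for all $i\in\Z$ we can define cosets of $\Z$ in $\Z_{(p)}$ by
$$\Lambda_i(s)=p^ic\bmod\Z\quad(s\text{ even}),\qquad\Lambda_i(s)=p^i(c+\alpha)\bmod\Z\quad(s\text{ odd}).$$
These two cosets are distinct. Let $\Lambda_i\subset\Q$ be their union. For $\mu\in\Lambda_i$, write the next larger element of $\Lambda_i$ as $\mu+\delta(\mu)$, and put $j(\mu)=(q+1)\delta(\mu)\in\{1,\dots,q\}$. The next smaller element is $\mu+\delta(\mu)-1$.

\begin{defi}\label{cycle}
A \emph{cycle} for $(c,\alpha)$ is a periodic sequence $(r_i)_{i\in\Z}$, with $r_i\in\Lambda_i$, whose digits $\lambda_i=pr_{i-1}-r_i$ satisfy the following conditions:
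\begin{itemize}
\item $0<\lambda_i\leq e$ for all $i$;
\item no $f$ consecutive digits are all equal to $e$.
\end{itemize}
\end{defi}

We fix a cycle until the end of Section \ref{exist}. Then $r_i=\sum_{l\geq1}\lambda_{i+l}p^{-l}>0$, so Section \ref{filt} applies. Note that $m_i\in\Lambda_i(s)$ if and only if $r_{i-1}\in\Lambda_{i-1}(s)$.

Choose $d$ divisible by $2f$ and by the period of the cycle, and such that $Nc\in\Z$. Then $\Lambda_i\subset\frac1N\Z$. Let $K$ be the unramified extension of $F$ with residue field $\F$.

\subsection{The twisted Kummer sequence and its symbols}

Let $T\to\Omega_K$ be the $\mu_N$-torsor $t^N=\varpi^{Nc}u^{N\alpha}$. Let $\G_T$ be the \'etale sheaf of $\mu_N$-equivariant maps from $T$ to $\G$. Its sections are the tuples $(X_i)$ with $X_i\in t^{p^i}\cO$ and $|X_i|<1$. There is an exact sequence
$$0\longrightarrow\cE\longrightarrow\G_T\xrightarrow{\ [p]\ }\G_T\longrightarrow0,$$
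where $\cE$ is a local system of rank one over $\F$. On $\Omega_{\breve F}$ we have
\begin{equation}\label{E}
\cE\simeq\cL_\alpha\otimes\cyc\,\omega^{-c}.
\end{equation}
A section $X$ of $\G_T$ defines an $\cE$-torsor $\partial X=[p]^{-1}(X)$.

We use three rings of functions over $K$:
\begin{itemize}
\item for a vertex $s$, the ring $A_s$ of overconvergent functions on its affinoid;
\item for an edge $\eps$, the ring $A_\eps$ of bounded functions on its open annulus;
\item for an edge $\eps$ at $s$, the ring $A_{s,\eps}$ of germs of bounded functions at the extremity of this annulus that touches $s$.
\end{itemize}
The last ring contains the first two, and $v_s$ extends to it. We write $\G_T(s)$, $\G_T(\eps)$ and $\G_T(s,\eps)$ for the groups of tuples $X_i\in t^{p^i}A$, where $A$ is the relevant ring, whose valuations at the relevant vertices are positive. The group law converges on these tuples, after shrinking the domain in the case of germs.

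The valuation $v_s$ of a nonzero element of $t^{p^i}A_{s,\eps}$ lies in $\Lambda_i(s)$. Over $K(\varpi^{1/N})$ we view such an element as a function on $S$, by setting $t=\varpi^cw^{(q+1)\alpha}$. If $\mu\in\frac1N\Z$ and $v_s(X)\geq\mu$, let $\red_\mu(X)$ be the reduction of $\varpi^{-\mu}X$. It is a Laurent series at the end $P$ of $H$ that corresponds to $\eps$. It is zero unless $\mu\in\Lambda_i(s)$.

\begin{lemm}\label{lift}
Let $\mu\in\Lambda_i(s)$, and let $\eps$ join $s$ to $s'$.
\begin{enumerate}
\item The image of $\red_\mu$ is $V(j(\mu))$ for the ring $A_s$, and $V_P(j(\mu))$ for the ring $A_{s,\eps}$.
\item Let $\psi\in V_P(j(\mu))$ have order $o$. There is $b\in t^{p^i}A_\eps$ with $v_s(b)=\mu$ and $\red_\mu(b)=\psi$, such that $v_{s'}(b)=\mu+o/(q+1)$ and the reduction of $b$ at $s'$ has order $-o$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\xi$ be a coordinate on the annulus with $v_s(\xi)=0$ and $v_{s'}(\xi)=1$. Since $u$ is a unit, the valuation of a monomial $t^{p^i}\varpi^a\xi^l$ is an affine function along the edge. Its slope, multiplied by $q+1$, is the order of its reduction at $s$. It is also minus the order of its reduction at $s'$. If the valuation at $s$ is $\mu$, then the valuation at $s'$ lies in $\mu+\delta(\mu)+\Z$. So the order at $s$ is congruent to $j(\mu)$.

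The reduction of $t^{p^i}\varpi^a$ is a unit on the affine part of $H$ and an eigenvector for $\mu_{q+1}$. It therefore generates the eigenspaces in (1) over the corresponding rings of functions of $z$. This gives (1). For (2), expand $\psi$ in the reductions of the monomials and take Teichm\"uller lifts of the coefficients. The resulting series is bounded on the annulus, and its first term dominates at $s'$.
\end{proof}

We use the subgroups $B^\nu$ for the valuation $v_s$. For $\nu\in\frac1N\Z_{\geq0}$ and $X\in B^\nu$, define the \emph{symbol}
$$\sym_\nu(X)=(\red_{m_i+\nu}X_i)_{i\in\Z/d}.$$
By Lemma \ref{box}, this is a homomorphism with kernel $B^{\nu+1/N}$.

\subsection{Improving an approximate gluing}

Fix a vertex $s_0$, and write $|s|$ for the distance from $s_0$ to $s$. At a vertex $s\neq s_0$, the edge leading towards $s_0$ is called \emph{inner} and the others are \emph{outer}. All edges at $s_0$ are outer.

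\begin{defi}
A \emph{configuration} is a family of elements $a_s\in\G_T(s)$, $b_\eps\in\G_T(\eps)$ and $h_{s,\eps}\in\G_T(s,\eps)$. Its \emph{defects} are
$$\Delta_{s,\eps}=a_s\ominus b_\eps\ominus[p]h_{s,\eps}.$$
It has \emph{precision} $\kappa\in\frac1N\Z_{>0}$ if, for all $(s,\eps)$:
\begin{itemize}
\item $\Delta_{s,\eps}\in B^0$, and no component of $\sym_0(\Delta_{s,\eps})$ has a pole;
\item if $|s|<\kappa$, then $\Delta_{s,\eps}\in B^{\min(\kappa-|s|,\,2e)}$.
\end{itemize}
\end{defi}

The defects depend additively on the configuration, and these conditions define subgroups.

\begin{prop}\label{step}
A configuration of precision $\kappa$ can be modified to have precision $\kappa+1/N$. The modification involves only the vertices $s$ with $0\leq\kappa-|s|<2e$ and the edges at these vertices. It changes $a_s$ by an element of $B^{\kappa-|s|}$.
\end{prop}

\begin{proof}
Let $s$ be such a vertex and put $\nu=\kappa-|s|$. We must cancel the symbols $\sym_\nu(\Delta_{s,\eps})$. Since symbols are additive, we treat one index $i$ at a time. We may assume that $\mu=m_i+\nu$ lies in $\Lambda_i(s)$. Put $j=j(\mu)$, and let $\psi_P\in V_P(j)$ be the $i$-th components of the symbols at the various ends. Let $P_0$ be the inner end, or any end if $s=s_0$.

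\smallskip
\emph{Correction at the vertex when $\nu>0$.} Take $\varphi$ as in Lemma \ref{app1}. Lift it to a tuple concentrated in position $i$, and subtract this tuple from $a_s$. The new symbols satisfy
\begin{equation}\label{c1}
\ord\psi_P\geq j-(q+1)\ \text{ for all }P,\qquad\ord\psi_{P_0}\geq j+q+1.
\end{equation}

\smallskip
\emph{Correction at the vertex when $\nu=0$.} Here the $\psi_P$ have no poles, so their orders are at least $j$. Let $l\geq1$ be minimal with $\lambda_{i-l}<e$. By Definition \ref{cycle}, $Q=p^l$ divides $q$. Take $\varphi$ and $g_P$ as in Lemma \ref{app2}. Since $\F$ is perfect, we can rescale them so that $\psi_{P_0}-(\varphi-g_{P_0}^Q)$ has order greater than $j$.

We claim that $g_P^Q$, placed in position $i$, is the symbol of an element $[p]h\in B^0$. Let $\bar p\in\F^\times$ be the reduction of $p/\varpi^e$. Define series $\gamma_1,\dots,\gamma_l$ by
$$\gamma_1=g_P^{Q/p},\qquad\gamma_{a+1}^p=-\bar p\,\gamma_a\quad(1\leq a<l).$$
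This is possible because $\gamma_a$ is a constant multiple of $g_P^{Q/p^a}$. We have $pr_{i-1}=m_i$, and $pr_{i-a-1}=r_{i-a}+e$ for $1\leq a<l$. Hence $r_{i-a}\in\Lambda_{i-a}(s)$ and $\gamma_a\in V_P(j(r_{i-a}))$ for $1\leq a\leq l$. Lift $\gamma_a$, at the level $r_{i-a}$, to a tuple $h^{(a)}$ concentrated in position $i-a$. By Lemma \ref{box}(2), $[p]h^{(a)}$ lies in $B^0$. Its symbol consists of $\gamma_a^p$ in position $i-a+1$ and, when $a<l$, of $\bar p\gamma_a$ in position $i-a$. These symbols telescope, which proves the claim.

We can therefore subtract $\varphi-g_P^Q$ from $\psi_P$ by modifying $a_s$ and the $h_{s,\eps}$. The new symbols satisfy
\begin{equation}\label{c2}
\ord\psi_P\geq j\ \text{ for all }P,\qquad\ord\psi_{P_0}\geq j+q+1.
\end{equation}

\smallskip
\emph{Correction on the edges.} In both cases, we cancel each remaining $\psi_P\neq0$ by adding to $b_\eps$ the lift of Lemma \ref{lift}(2), placed in position $i$. Let $o=\ord\psi_P$, and let $s'$ be the other vertex of $\eps$. The defect $\Delta_{s',\eps}$ changes by an element of $B^{\nu'}$, where
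$$\nu'=\nu+\frac o{q+1}.$$
We check that $\nu'\geq0$ and that this change satisfies the conditions for precision $\kappa+1/N$.

If $o>0$, then $\nu'>0$. If $o<0$, then $\nu>0$ by \eqref{c2}, and $o=j-(q+1)$ by \eqref{c1}. So $m_i+\nu'$ is the element of $\Lambda_i$ just below $\mu$. It is at least $m_i$, because $m_i\in\Lambda_i$ and $m_i<\mu$. Thus $\nu'\geq0$. In this case the reduction at $s'$ has order $-o>0$, so it has no pole. This proves the first condition.

If $\eps$ is outer, then $\nu'>\nu-1=\kappa-|s'|$. If $\eps$ is inner, then $\nu'>\nu+1=\kappa-|s'|$. All these numbers lie in $\frac1N\Z$, so the second condition follows.

The corrections made at one vertex therefore do not disturb the conditions required at its neighbours. We make them at all the vertices concerned at once.
\end{proof}

\begin{rema}\label{root}
At $s_0$ there is no inner edge. So $a_{s_0}$ need not be changed if the first condition in \eqref{c1} already holds.
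\end{rema}

\subsection{Each cycle gives an eigenvector}\label{exist}

\begin{theo}\label{eigen}
Suppose that $(c,\alpha)$ has a cycle. Then $H^1(\Omega_C,\cL_\alpha)\otimes\F$ contains a nonzero vector, fixed by an open subgroup of $G_F$, on which $I_F$ acts by $\cyc^{-1}\omega^c$.
\end{theo}

\begin{proof}
Choose $i$ with $\lambda_i<e$, and choose $s_0$ so that $m_i\notin\Lambda_i(s_0)$. Put $\delta=\delta(m_i)$, $j=j(m_i)$ and $\mu=m_i+\delta$. Then $\mu\in\Lambda_i(s_0)$ and $j(\mu)=q+1-j$. The function $\varphi=x^{j-1}y$ lies in $V(j(\mu))$ and has order at least $-j$ at every end. It is not a $p$-th power in $\F(H)$, since
$$d\varphi=x^j\Bigl(1+\frac{jz}{z^q-z}\Bigr)dz\neq0.$$

Let $a_{s_0}$ be a lift of $\varphi$ at the level $\mu$, concentrated in position $i$, and set all the other data equal to zero. This configuration has precision $\delta$. Apply Proposition \ref{step} repeatedly. Each vertex and each edge is involved only finitely many times, so we obtain a configuration whose defects all lie in $B^{2e}$. By Remark \ref{root}, the first step leaves $a_{s_0}$ unchanged. Hence the final $a_{s_0}$ lies in $B^\delta$ and has the same symbol as the initial one.

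By Lemma \ref{box}(3), each defect lies in the image of $[p]$ on a thin annulus. So $\partial a_s$ and $\partial b_\eps$ are isomorphic there. Small strict neighbourhoods of the vertex affinoids, together with the open annuli, form an admissible covering of $\Omega_K$ with no triple intersections. The torsors therefore glue to an $\cE$-torsor on $\Omega_K$.

Suppose that this torsor is trivial at the Gauss point of $s_0$. Then $a_{s_0}=[p]h$ over the completed residue field, and $v(h_l)\geq r_l$ for all $l$ by Lemma \ref{box}(2). Put $\bar h_l=\red_{r_l}(h_l)$. The vanishing of $\sym_0(a_{s_0})$ means that
$$\bar h_{l-1}^{\,p}=0\ \text{ if }\lambda_l<e,\qquad\bar h_{l-1}^{\,p}+\bar p\,\bar h_l=0\ \text{ if }\lambda_l=e.$$
Descending from $l=i$, we find that all the $\bar h_l$ vanish. The number $r_i+e$ lies in $\Lambda_i$ and exceeds $m_i$, so it is at least $\mu$. Thus $v(ph_i)>\mu$. Also $m_i+e>\mu$. By Lemma \ref{box}(2), $\varphi=\red_\mu(h_{i-1}^p)$ is then a $p$-th power, which is a contradiction.

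The torsor is therefore nontrivial on $U_{s_0,K}$. Since $H^0(U_{s_0,C},\cE)=0$, it remains nontrivial on $U_{s_0,C}$. We obtain a nonzero $G_K$-invariant class in $H^1(\Omega_C,\cE)$, and we conclude by \eqref{E}.
\end{proof}

\subsection{Existence of cycles}

\begin{prop}\label{cycles}
\begin{enumerate}
\item If $2e>p$, there is an $\alpha$ such that $(c,\alpha)$ has a cycle for every $c$.
\item If $F\neq\Q_p$, there is an $\alpha$ such that $(c,\alpha)$ has a cycle for infinitely many classes $c$ modulo $\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $\alpha=1/2$ if $p$ is odd, and any $\alpha$ if $p=2$. For $r\in\Lambda_i$, the set $\Lambda_i\cap(r,r+e)$ meets $p\Z_{(p)}$. Indeed, for $p$ odd it consists of the $2e-1\geq p$ numbers $r+a/2$ with $0<a<2e$. For $p=2$ it contains two numbers that differ by $1$.

Given $r_i\in\Lambda_i$, let $m_i$ be the smallest element of $\Lambda_i\cap(r_i,r_i+e)\cap p\Z_{(p)}$, and put $r_{i-1}=m_i/p\in\Lambda_{i-1}$. Starting from any $r_0\in\Lambda_0$, this defines a sequence $r_0,r_{-1},r_{-2},\dots$. It is bounded, its denominators are bounded, and the rule that defines it is periodic in $i$. So it is eventually periodic, with a period divisible by that of $(\Lambda_i)$. Its periodic part extends to a cycle.

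(2) Consider a periodic sequence $(\delta_i,\lambda_i)$, with $\delta_i\in\frac1{q+1}\Z\cap(0,1)$ and with the $\lambda_i$ as in Definition \ref{cycle}. Assume that each step is of one of the following two kinds:
$$\text{(A)}\quad\lambda_i=1-\delta_i,\quad\delta_{i+1}\equiv-p\delta_i\bmod\Z;\qquad\qquad\text{(B)}\quad\lambda_i=1,\quad\delta_{i+1}\equiv p\delta_i\bmod\Z.$$
Put $m_i=\sum_{l\geq0}\lambda_{i+l}p^{-l}$ and $r_i=m_i-\lambda_i$. These numbers lie in $\Z_{(p)}$ by periodicity, and $m_{i+1}=pr_i$. In both cases $r_i$ is congruent modulo $\Z$ to an element of the pair $\{m_i,m_i+\delta_i\}$, and multiplication by $p$ carries this pair to the next one. So $(r_i)$ is a cycle for $(m_0,\delta_0)$. As $0<m_0\leq2$, it is enough to obtain infinitely many values of $m_0$ with $\delta_0$ fixed.

Suppose $e\geq2$. If $p=2$, we apply (1). If $p$ is odd, we take $\delta_i=1/2$ for all $i$. Every periodic sequence of digits $1/2$ and $1$ is then allowed, and distinct sequences give distinct values of $m_0$.

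Suppose $e=1$ and $f\geq2$, and take $\delta_0=1/(q+1)$. Both blocks of steps $\mathrm{AB}^{f-1}$ and $\mathrm A^{2f}$ lead from $\delta_0$ back to $\delta_0$. Every periodic concatenation of them is allowed. The value of $m$ at the start of a block is an affine contraction of its value at the end. Call these two contractions $\beta$ and $\gamma$. All digits of the first block are at least $q/(q+1)$, and one of them is larger. All digits of the second are at most $q/(q+1)$. So $\beta$ and $\gamma$ have different fixed points. It follows that the maps $\gamma\beta^a$, for $a\geq0$, have pairwise distinct fixed points, since a point fixed by two of them would be fixed by $\beta$ and by $\gamma$. These fixed points are the required values of $m_0$.
\end{proof}

\section{Smooth classes come locally from compact quotients}

\subsection{Reminders on the Drinfeld tower}\label{tower}

Let $D$ be the quaternion division algebra over $F$, and put $\bar G=\GL_2(F)/\varpi^\Z$. Let $M_m$ be the quotient by $\varpi^\Z$ of the $m$-th space in the Drinfeld tower (\cite{Dr}; see the introduction of \cite{CDN2}). It is a $\bar G$-equivariant finite \'etale covering of $\Omega$, defined over $F$. Over $\breve F$ it is Galois with group $D^\times/\varpi^\Z(1+\mathfrak m_D^m)$. We write $M=M_1$.

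The space $M_{\breve F}$ is the disjoint union of two $\F_{q^2}^\times$-torsors over $\Omega_{\breve F}$. Each has $q-1$ geometric components, and each component is isomorphic to $S_C$ as a covering of $\Omega_C$ (\cite{Tei}, \cite{Jun}).

Over a finite unramified extension of $F$, the direct image of $\F_{q^2}$ from $M$ to $\Omega$ is therefore a sum of local systems of rank one. Each summand is a twist of $\F_{q^2}$ or of some $\cL_\alpha$ by a Galois character of finite order. Every $\alpha$ appears.

Let $M(s)\subset M_C$ be the inverse image of $U_s$. For an edge $\eps$ joining $s$ to $s'$, put $M(\eps)=M(s)\cap M(s')$. In each component of $M_C$ these affinoids are connected, and the nerve of the covering is a tree. So for every $\F_p$-vector space $V$, the Mayer--Vietoris sequence gives
\begin{equation}\label{MV}
H^1(M_C,V)=\ker\Bigl(\prod_sH^1(M(s),\F_p)\otimes V\longrightarrow\prod_\eps H^1(M(\eps),\F_p)\otimes V\Bigr).
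\end{equation}

\begin{defi}
Let $H^1(M_C,\F_p)^{\mathrm{sm}}$ be the space of classes fixed by an open subgroup of $G_F$. Let $\Theta$ be the set of characters of $I_F$ that occur in it.
\end{defi}

We fix a torsion-free discrete cocompact subgroup $\Gamma_0\subset\SL_2(F)$. It acts freely on $\cT$ and preserves parity. For $\Gamma$ of finite index in $\Gamma_0$, the quotient $\Gamma\bs M$ is a smooth projective curve over $F$.

\subsection{A finiteness lemma}

The next lemma is a weak form of the finite presentation theorem of \cite{CDN2}. We give a direct proof.

\begin{lemm}\label{finite}
For every finite extension $L$ of $F$, the image of $H^1(M_C,\F_p)^{G_L}$ in $H^1(M(s),\F_p)$ is finite.
\end{lemm}

\begin{proof}
We may enlarge $L$, and we assume that $\mu_p\subset L$. Let $Y\Subset Y'$ be the affinoids of $M_L$ above the balls of radii $1/2$ and $1$ around $s$. By the Hochschild--Serre spectral sequence, the map $H^1(Y',\F_p)\to H^1(Y'_C,\F_p)^{G_L}$ has finite cokernel. By Kummer theory, it is enough to show that $\mathrm{Pic}(Y')$ is finite and that $\cO(Y')^\times$ has finite image in $\cO(Y)^\times/p$.

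For $\Gamma$ small, $Y'$ embeds in $\Gamma\bs M$. After enlarging $L$, each component of $Y'$ is an affinoid in a geometrically connected projective curve $X$, and its complement contains a nonempty open subset of $X(L)$. Differences of points of this subset generate an open subgroup of the compact group $\mathrm{Jac}(X)(L)$. So these points generate a subgroup of finite index in $\mathrm{Pic}(X)$. The quotient maps onto the Picard group of the component, which is therefore finite.

The group $\cO(Y')^\times/(1+\cO(Y')^{\circ\circ})$ is finitely generated. Indeed, the valuations at the finitely many Shilov points are discrete, and the unit group of the reduction is finitely generated. Since $Y\Subset Y'$ and $L$ is locally compact, $1+\cO(Y')^{\circ\circ}$ has relatively compact image in $\cO(Y)^\times$. The $p$-th powers form an open subgroup of $\cO(Y)^\times$, and the lemma follows.
\end{proof}

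\subsection{Periodic approximation}

\begin{theo}\label{periodic}
Let $\eta\in H^1(M_C,\F_p)^{\mathrm{sm}}$ and let $s_0$ be a vertex. There is a subgroup $\Gamma$ of finite index in $\Gamma_0$ such that $\eta|_{M(s_0)}$ is the pullback of a class in $H^1(\Gamma\bs M_C,\F_p)$.
\end{theo}

\begin{proof}
Choose $L$ such that $\eta$ lies in $Z=H^1(M_C,\F_p)^{G_L}$. Let $Z_s$ and $Z_\eps$ be the images of $Z$ in the cohomology of $M(s)$ and of $M(\eps)$. These groups are finite by Lemma \ref{finite}, and the restriction maps $Z_s\to Z_\eps$ are surjective. Since $Z$ is stable under $\Gamma_0$, we may regard them as attached to the vertices and edges of the finite graph $\Gamma_0\bs\cT$.

Let $b$ be a common multiple of the orders of the $Z_s$. For each vertex $s$ of this graph, choose a set $X_s$ with $b$ elements and a labelling $X_s\to Z_s$ whose fibres all have the same size. If $\eps$ joins $s$ to $s'$, then all fibres of $X_s\to Z_\eps$ and of $X_{s'}\to Z_\eps$ have $b/|Z_\eps|$ elements. So there is a bijection $X_s\to X_{s'}$ over $Z_\eps$.

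These bijections define a finite covering of $\Gamma_0\bs\cT$ with labelled vertices. Lift the map $\cT\to\Gamma_0\bs\cT$ to this covering, sending $s_0$ to a vertex with label $\eta|_{M(s_0)}$. The image is a component of the form $\Gamma\bs\cT$.

The curve $\Gamma\bs M_C$ is covered by the $M(s)$, for $s\in\Gamma\bs\cT$, with no triple intersections. The labels give torsors on these affinoids, and they are isomorphic on the overlaps $M(\eps)$. They glue to the required torsor.
\end{proof}

\begin{coro}\label{thetaGamma}
Each $\theta\in\Theta$ occurs in $H^1(\Gamma\bs M_C,\F_p)$ for all sufficiently small $\Gamma$ of finite index in $\Gamma_0$.
\end{coro}

\begin{proof}
The character $\theta$ occurs in a finite $G_F$-stable subspace $W$ of $H^1(M_C,\F_p)^{\mathrm{sm}}$. By \eqref{MV}, $W$ embeds in a finite sum of groups $H^1(M(s),\F_p)$. By Theorem \ref{periodic}, for $\Gamma$ small, the image of $W$ in each of them lies in the image of $H^1(\Gamma\bs M_C,\F_p)$. All these maps are Galois equivariant.
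\end{proof}

\section{An upper bound when the ramification is small}

\begin{prop}\label{bound}
Suppose that $2e<p$. As $d$ runs through the multiples of $2f$, the number of $\theta\in\Theta$ of order dividing $p^d-1$ is $O\bigl((p^{2f}-1)^{d/2f}\bigr)$. In particular it is $o(p^d)$.
\end{prop}

\begin{proof}
\emph{Reduction to an abelian variety with good reduction.} By Section \ref{tower}, the action of $\Gamma_0$ on $M$ makes $\cL_{1/(q+1)}$ equivariant over $\breve F$. Two actions on a rank one local system with finite coefficients differ by a character of finite order. After shrinking $\Gamma_0$, we may thus assume that it acts on the $\mu_{q+1}$-torsor $S_{\breve F}$ and that the decomposition of Section \ref{tower} is equivariant. By Corollary \ref{thetaGamma}, and up to inversion and finitely many fixed twists, it is enough to count the characters occurring in the groups $\mathrm{Jac}(\Gamma\bs S)[p]$ as $\Gamma$ varies.

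The part fixed by $\mu_{q+1}$ comes from the Mumford curve $\Gamma\bs\Omega$. It contributes only $1$ and $\cyc$. The remaining part is $A[p]$, where $A$ is the Prym variety of the covering.

Over $L=\breve F(\varpi^{1/(q+1)})$, the curve $\Gamma\bs S$ has semistable reduction. By Section \ref{tame}, its components are copies of $H$, and its dual graph is $\Gamma\bs\cT$, on which $\mu_{q+1}$ acts trivially. So $A$ has good reduction over $L$, and the special fibre of $A[p]$ is a product of copies of $\mathrm{Jac}(H)[p]$. The Hermitian curve has a model over $\F_{q^2}$ whose Frobenius acts on the Jacobian as $-q$. Hence the $2f$-th power of Frobenius vanishes on this special fibre.

The component at $s$ is generated by the reduction of $\varpi^{-v_s(u)/(q+1)}w$. So $\mathrm{Gal}(L/\breve F)$ acts trivially on the even components, and it acts on all the odd components through one isomorphism with $\mu_{q+1}$. Decompose $A[p]\otimes_{\F_p}\F$ under $\mu_{q+1}$, where $\F=\F_{p^d}$. On the special fibre of each summand we then have
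\begin{equation}\label{rel}
(\sigma-1)(\sigma-\omega^\beta(\sigma))=0\qquad\text{for }\sigma\in\mathrm{Gal}(L/\breve F),
\end{equation}
for some $\beta\in\frac1{q+1}\Z\setminus\Z$.

\smallskip
\emph{Raynaud's equations.} Let $\theta:I_F\to\F^\times$ occur in this summand. Taking schematic closures gives a finite flat subquotient $\mathcal H$ over $\cO_L$, with a descent datum, whose generic fibre is $\theta$. It is a scheme in $\F$-vector spaces of rank one. By \cite[1.2.2 and 1.5.1]{Ray}, it has equations
$$Z_{i-1}^p=b_iZ_i\quad(i\in\Z/d),\qquad0\leq v(b_i)\leq e,$$
where $Z_i$ generates the part of the augmentation ideal on which $\F^\times$ acts by the $p^i$-th power of the Teichm\"uller character. The $2f$-th power of Frobenius vanishes on the special fibre of $\mathcal H$. So no $2f$ consecutive $b_i$ are all units.

Since $L/\breve F$ is tame, we can choose each $Z_i$ to be an eigenvector for the descent datum. Write its character as $\omega^{\gamma_i}$, with $\gamma_i\in\frac1{q+1}\Z/\Z$. Then
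$$v(b_i)\equiv p\gamma_{i-1}-\gamma_i\bmod\Z.$$
If $v(b_i)>0$, then $Z_i$ is nonzero in the cotangent space of the special fibre. Relation \eqref{rel} then gives $\gamma_i\in\{0,p^i\beta\}$, after replacing $\beta$ by $-\beta$ if the conventions require it. If $v(b_i)=0$, then $\gamma_i=p\gamma_{i-1}$. Hence $\gamma_i\in\{0,p^i\beta\}$ for all $i$.

\smallskip
\emph{Counting.} At a nonzero point of $\mathcal H$, the valuation of $Z_0$ is determined by the numbers $v(b_i)$. This valuation and $\gamma_0$ determine $\theta$. Given $\gamma_{i-1}$, there are at most $2e+1$ choices for the pair $(\gamma_i,v(b_i))$: there are $e+1$ with $v(b_i)$ an integer, and $e$ others. Exactly one of them has $v(b_i)=0$. A block of $2f$ steps therefore allows at most $(2e+1)^{2f}-1\leq p^{2f}-1$ choices. The number of pairs $(\beta,\gamma_0)$ is bounded independently of $d$ and $\Gamma$, and the estimate follows.
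\end{proof}

\section{From the Drinfeld tower to Scholze's functor}

\subsection{Reminders, and reduction to irreducible representations}

The Lubin--Tate space of height $n$ at infinite level is a $\GL_n(F)$-torsor over $\PP^{n-1}_C$. The sheaf $\mathcal F_\pi$ is the one associated with $\pi$ by this torsor. Let $D_n$ be the division algebra of invariant $1/n$ over $F$. For $\pi$ admissible, $J^i(\pi)$ is an admissible representation of $D_n^\times$, and the commuting action of the Weil group extends continuously to $G_F$ (\cite[Theorem 1.1]{Sc1}). We use \cite{Sc2} for the cohomology of diamonds and of their quotient stacks.

\begin{lemm}\label{irred}
Suppose that $\theta$ occurs in $J^i(\pi)$, with $\pi$ admissible. Let $\rho$ be an irreducible representation of $G_F$ whose restriction to $I_F$ contains $\theta$. Then $\rho$ occurs in $J^i(\pi')$ for some irreducible admissible $\pi'$. Moreover, $\theta$ occurs in $J^i(\pi'')$ for some admissible $\pi''$ on which the central element $\varpi$ acts trivially.
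\end{lemm}

\begin{proof}
Quotients of admissible representations are admissible, and a nonzero admissible representation has a simple subobject. So $\pi$ has an exhaustive transfinite filtration with simple graded pieces. The functor $J^i$ is half exact and commutes with filtered colimits. Hence $\theta$ occurs in $J^i$ of one graded piece. After a finite extension of the coefficients, we can take this piece to be absolutely irreducible. Some unramified twist of $\rho$ then occurs in its $J^i$.

Let $\chi$ be an unramified character of $F^\times$. The height function on the Lubin--Tate space trivializes $\mathcal F_{\chi\circ\det}$, and the Weil descent datum shifts the height by one. So twisting by $\chi\circ\det$ twists $J^i$ by the unramified character that sends Frobenius to $\chi(\varpi)^{\pm1}$. Suitable choices of $\chi$ give $\pi'$ and $\pi''$.
\end{proof}

\subsection{Comparison in height two}

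Put $M_\infty=\varprojlim_mM_{m,C}$ and $D^1=1+\mathfrak m_D$. The isomorphism between the two towers makes $M_\infty$ a $\bar G$-torsor over $\PP^1_C$, compatibly with $D^\times$ and with the Weil group. It is the quotient by $\varpi^\Z$ of the Lubin--Tate torsor (\cite{Fal}, \cite{Far}, \cite{SW}). The identification of equivariant sheaves on the two period spaces, and the passage to the limit in cohomology, are treated in \cite{Far}. The first half of the next proof follows Scholze's computation for arithmetic groups in \cite{Sc1}. A spectral sequence like the one in the second half appears in \cite{CDN2}.

\begin{theo}\label{compare}
Let $\theta$ be a character of $I_F$ with $\theta^q\neq\theta$. Then $\theta\in\Theta$ if and only if $\theta$ occurs in $J^1(\pi)$ for some admissible representation $\pi$ of $\GL_2(F)$.
\end{theo}

\begin{proof}
Let $I'$ be the kernel of $\omega^{1/(q-1)}$. By hypothesis $\theta$ is nontrivial on $I'$. On the components of each half of $M_C$, inertia commutes with a simply transitive action of a cyclic group of order $q-1$. So $I'$ acts trivially on $\pi_0(M_C)$. On each fibre of $\pi_0(M_{m,C})\to\pi_0(M_C)$, it commutes with a transitive action of the pro-$p$ group $D^1$. So $I'$ acts on $\pi_0(M_{m,C})$ through a $p$-group. Consequently $\theta$ does not occur in any of the groups below that are built from $H^0$.

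\smallskip
Suppose that $\theta\in\Theta$, and choose $\Gamma$ as in Corollary \ref{thetaGamma}. The representation $\pi=C^\infty(\Gamma\bs\bar G,\F_p)$ is admissible, because $\Gamma\bs\bar G$ is compact. The map $\Gamma\bs M_\infty\to\PP^1_C$ is, pro-\'etale locally, a product with this profinite set. The direct image of $\F_p$ is $\mathcal F_\pi$, and the higher direct images vanish. Hence
$$J^1(\pi)=H^1(\Gamma\bs M_\infty,\F_p)=\varinjlim_mH^1(\Gamma\bs M_{m,C},\F_p).$$
The kernel of the map from level $1$ to level $m$ is
$$H^1\bigl(D^1/(1+\mathfrak m_D^m),\,H^0(\Gamma\bs M_{m,C},\F_p)\bigr),$$
in which $\theta$ does not occur. Since $\theta$ occurs at level $1$, it occurs in $J^1(\pi)$.

\smallskip
Conversely, suppose that $\theta$ occurs in $J^1(\pi)$. By Lemma \ref{irred}, we may assume that $\pi$ is a representation of $\bar G$. Filter $J^1(\pi)$ by the kernels of the powers of the augmentation ideal of $D^1$. This filtration is exhaustive. As $D^1$ is topologically finitely generated, each graded piece embeds, compatibly with Galois, in a finite sum of copies of the previous one. So $\theta$ occurs in the finite group $J^1(\pi)^{D^1}$.

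Consider the stack $\mathcal Y=[\PP^1_C/D^1]=[M_C/\bar G]$, with the sheaf defined by $\pi$. Its two presentations give exact sequences, equivariant for the Weil group:
\begin{gather*}
0\to H^1(D^1,J^0(\pi))\to H^1(\mathcal Y,\pi)\to J^1(\pi)^{D^1}\to H^2(D^1,J^0(\pi)),\\
0\to H^1(\bar G,H^0(M_C,\pi))\to H^1(\mathcal Y,\pi)\to H^1(M_C,\pi).
\end{gather*}
Here $J^0(\pi)$ is admissible and is contained in $\varinjlim_mH^0(M_{m,C},\pi)$. By the first sequence, $H^1(\mathcal Y,\pi)$ is finite and $\theta$ occurs in it. By the second, $\theta$ occurs in its image $W\subset H^1(M_C,\pi)$.

By \eqref{MV}, $W$ embeds in a finite sum of smooth $G_F$-modules. So it is fixed by the Weil group of some finite extension $L$ of $F$. Applying \eqref{MV} again, vertex by vertex, we see that it is fixed by $G_L$. Finally, the $\F_p$-linear forms on $\pi$ define equivariant maps $W\to H^1(M_C,\F_p)^{\mathrm{sm}}$, and these are jointly injective by \eqref{MV}. Hence $\theta\in\Theta$.
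\end{proof}

\subsection{Raising the height}

\begin{prop}\label{raise}
Let $n\geq2$, and let $\pi_0$ be an admissible representation of $\GL_{n-1}(F)/\varpi^\Z$. Let $P\subset\GL_n(F)$ be the stabilizer of a line, and put
$$\pi=\mathrm{Ind}_P^{\GL_n(F)}\bigl(C^\infty(F^\times/\varpi^\Z)\boxtimes\pi_0\bigr).$$
This is an admissible representation on which $\varpi$ acts trivially. If $\theta$ occurs in $J^b(\pi_0)$, then it occurs in $J^{b+1}(\pi)$.
\end{prop}

\begin{proof}
Parabolic induction preserves admissibility. Let $Y$ be the diamond over $k$ of nonzero sections of $\cO(1/n)$ on the Fargues--Fontaine curve, taken modulo $\varpi^\Z$. By \cite[II.2]{FS}, it is the quotient of $\operatorname{Spd}k((t))$ by $t\mapsto t^{q^n}$. Its finite \'etale coverings are therefore those of the local field $E=\F_{q^n}((t))$. The quotient of $\cO(1/n)$ by a nonzero section is geometrically isomorphic to $\cO(1/(n-1))$. This gives a continuous homomorphism
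$$G_E\longrightarrow D_{n-1}^\times/\varpi^\Z.$$
Let $\mathcal G$ be its image, a compact $p$-adic Lie group.

We use the partial K\"unneth formula of Hansen and Mann (\cite{HM}, which extends \cite{JL}). For an induction from $\GL_1\times\GL_{n-1}$, it expresses Scholze's functor as the cohomology of $Y_C/\cO_F^\times$ with coefficients in the first factor tensored with Scholze's functor of the second. In our case it gives a spectral sequence
$$H^a(Y_C,J^b(\pi_0))\Longrightarrow J^{a+b}(\pi).$$
This is the Leray spectral sequence of the bundle over $Y_C$ whose fibres are the period spaces $\PP^{n-2}$ of the quotient bundle. In particular it is equivariant for $I_F$.

For a smooth $\F_p[G_E]$-module $\tau$, the natural map $H^a(G_E,\tau)\to H^a(Y_C,\tau)$ is an isomorphism. Indeed, by colimits and the Hochschild--Serre spectral sequence, we may replace $E$ by a finite extension and take $\tau=\F_p$. The \'etale site of $Y_C$ is that of the Fargues--Fontaine curve of $E$ and $C^\flat$. This curve has $H^0(\cO)=E$ and no higher cohomology of $\cO$ (\cite[II.2]{FS}), so the Artin--Schreier sequence gives the claim. Since the map is natural in $C$, inertia acts on the terms of the spectral sequence only through $J^b(\pi_0)$.

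The field $E$ has $p$-cohomological dimension $1$. So the spectral sequence degenerates, and $H^1(G_E,\tau)$ embeds in $J^{b+1}(\pi)$ for $\tau=J^b(\pi_0)$.

Let $\tau_0\subset\tau$ be a finite submodule, stable under $G_E\times I_F$, in which $\theta$ occurs. The group $H^1(G_E,-)$ is infinite on every nonzero finite $\F_p[G_E]$-module. Indeed, it is the cokernel of $\phi-1$ on a nonzero \'etale $\phi$-module over $E$, and $\phi-1$ multiplies large pole orders by $p$ up to a bounded error. On such modules $H^0$ is finite and $H^2$ vanishes. By d\'evissage, $\theta$ occurs in $H^1(G_E,\tau_0)$ with infinite multiplicity.

On the other hand, a class in the kernel of $H^1(G_E,\tau_0)\to H^1(G_E,\tau)$ vanishes on the kernel of $G_E\to\mathcal G$. It thus comes from the finite group $H^1(\mathcal G,\tau_0)$. So $\theta$ occurs in $H^1(G_E,\tau)$.
\end{proof}

\section{Application to the Galois representations in the two towers}

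\subsection{The first Drinfeld covering}

\begin{theo}\label{mainDr}
If $F\neq\Q_p$, then $H^1(M_C,\F_p)\otimes k$ has irreducible smooth $G_F$-subrepresentations of arbitrarily large dimension. If $2e>p$, it contains an unramified twist of every irreducible smooth mod $p$ representation of $G_F$.
\end{theo}

\begin{proof}
Take $\alpha$ as in Proposition \ref{cycles}. By Section \ref{tower}, a fixed twist of $H^1(\Omega_C,\cL_\alpha)$ is a direct summand of $H^1(M_C,\F_{q^2})$. Theorem \ref{eigen} therefore gives eigenvectors for $I_F$ in $H^1(M_C,\F_p)^{\mathrm{sm}}\otimes k$. We obtain infinitely many characters $\theta$ in the first case, and all characters in the second.

The $G_F$-module generated by such an eigenvector has finite dimension, and $I_F$ acts on it through the characters $\theta^{q^a}$. So each of its irreducible subrepresentations contains $\theta$. Both assertions now follow from the description of irreducible representations recalled in the conventions.
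\end{proof}

\subsection{The Lubin--Tate tower in any height}

\begin{theo}\label{mainLT}
Let $F\neq\Q_p$ and $n\geq2$.
\begin{enumerate}
\item For every integer $b$, there is an absolutely irreducible admissible mod $p$ representation $\pi$ of $\GL_n(F)$ such that $J^{n-1}(\pi)$ has an absolutely irreducible $G_F$-subquotient of dimension greater than $b$.
\item If $2e>p$, every absolutely irreducible smooth mod $p$ representation of $G_F$ is a subquotient of $J^{n-1}(\pi)$ for some such $\pi$.
\end{enumerate}
\end{theo}

\begin{proof}
By Theorem \ref{mainDr}, the set $\Theta$ is infinite, and it contains all characters of $I_F$ if $2e>p$. Let $\theta\in\Theta$.

If $\theta^q\neq\theta$, then $\theta$ occurs in $J^1$ of an admissible representation of $\GL_2(F)$, by Theorem \ref{compare}. If $\theta^q=\theta$, it occurs in $J^0$ of a character of $\GL_1(F)$, by Lubin--Tate theory. In both cases we may assume that $\varpi$ acts trivially, by Lemma \ref{irred}. Applying Proposition \ref{raise} repeatedly, we find that $\theta$ occurs in $J^{n-1}$ of an admissible representation of $\GL_n(F)$.

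By Lemma \ref{irred}, every irreducible $\rho$ that contains $\theta$ then occurs in $J^{n-1}(\pi)$ for some irreducible admissible $\pi$. This proves (2). It also proves (1), because only finitely many $\theta$ belong to irreducible representations of dimension at most $b$.
\end{proof}

\subsection{Sharpness of the threshold in height two}

\begin{theo}\label{mainsharp}
Let $p$ be odd. The following are equivalent:
\begin{itemize}
\item every irreducible smooth mod $p$ representation of $G_F$ occurs in $J^1(\pi)$ for some admissible representation $\pi$ of $\GL_2(F)$;
\item $e>p/2$.
\end{itemize}
\end{theo}

\begin{proof}
If $e>p/2$, apply Theorem \ref{mainLT}. Otherwise $2e<p$. For $d$ large, Proposition \ref{bound} gives a character $\theta\notin\Theta$ of order dividing $p^d-1$ with $\theta^q\neq\theta$. By Theorem \ref{compare}, no irreducible representation that contains $\theta$ occurs in any $J^1(\pi)$.
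\end{proof}

\begin{rema}
For $F\neq\Q_p$ and $2e\leq p$, we do not determine $\Theta$ exactly. Theorem \ref{eigen} gives a sufficient condition on the digits and Section 5 gives a necessary one. The two conditions differ in how they treat the extreme digits $0$ and $e$. In particular, we do not know whether all irreducible representations occur when $F$ is a nontrivial unramified extension of $\Q_2$.
\end{rema}

\begin{thebibliography}{99}

\bibitem{Bow} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{CDN1} P. Colmez, G. Dospinescu, W. Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension $1$}, J. Amer. Math. Soc. 33 (2020).

\bibitem{CDN2} P. Colmez, G. Dospinescu, W. Nizio\l, \emph{Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld}, Forum Math. Pi 11 (2023); arXiv:2204.11214.

\bibitem{Dr} V. G. Drinfeld, \emph{Coverings of $p$-adic symmetric domains}, Funct. Anal. Appl. 10 (1976).

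\bibitem{Fal} G. Faltings, \emph{A relation between two moduli spaces studied by V. G. Drinfeld}, Contemp. Math. 300 (2002).

\bibitem{Far} L. Fargues, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld et applications cohomologiques}, in Progr. Math. 262, Birkh\"auser, 2008.

\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{Fon} J.-M. Fontaine, \emph{Groupes $p$-divisibles sur les corps locaux}, Ast\'erisque 47--48 (1977).

\bibitem{FvdP} J. Fresnel, M. van der Put, \emph{Rigid analytic geometry and its applications}, Progr. Math. 218, Birkh\"auser, 2004.

\bibitem{HM} D. Hansen, L. Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2207.04073.

\bibitem{JL} C. Johansson, J. Ludwig, \emph{A quotient of the Lubin--Tate tower II}, with an appendix by D. Hansen, arXiv:1812.08203.

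\bibitem{Jun} D. Junger, \emph{\'Equations pour le premier rev\^etement de l'espace sym\'etrique de Drinfeld}, arXiv:2202.01018.

\bibitem{Pan} L. Pan, \emph{First covering of the Drinfel'd upper half-plane and Banach representations of $\GL_2(\Q_p)$}, Algebra Number Theory 11 (2017).

\bibitem{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem{Sc1} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Sc2} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{SW} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem{Tay} J. Taylor, \emph{Line bundles on the first Drinfeld covering}, \'Epijournal G\'eom. Alg\'ebrique 8 (2024).

\bibitem{Tei} J. Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier 40 (1990).

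\end{thebibliography}

\end{document}
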